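\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\jx}{\langle x\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Perturbed Landau Hamiltonians]
{Absolutely continuous spectrum of perturbed\\ Landau Hamiltonians in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical decay exponent for the stability of the absolutely continuous spectrum of the three-dimensional Schr\"odinger operator with a constant magnetic field. This spectrum survives, with infinite multiplicity, under every bounded potential which is $O(|x|^{-2/3-\epsilon})$. No smoothness is needed. In contrast, a smooth potential which is $O(|x|^{-2/3+\epsilon})$ for every $\epsilon>0$ can remove it completely.
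\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

This paper concerns the effect of a slowly decaying electric potential on the Landau Hamiltonian in $\R^3$. This operator describes a charged particle in a constant magnetic field. The particle circles around a field line and moves freely along it, and the free motion produces absolutely continuous spectrum of infinite multiplicity. We ask for which $\alpha$ this spectrum persists under all potentials with $|V(x)|\le C(1+|x|)^{-\alpha}$.

For $\alpha>1$ it persists by the scattering theory of Avron, Herbst and Simon \cite{AHS}. The long range theory \cite{La,GL} allows slower decay, but requires the derivatives of $V$ to decay faster than $V$ itself. We know of no earlier result which covers all potentials obeying the above bound with some $\alpha\le1$. For one-dimensional Schr\"odinger operators the corresponding problem is solved. Kiselev \cite{Ki} passed the short range threshold by using the almost everywhere convergence of Fourier integrals. Christ and Kiselev \cite{CK} and Remling \cite{Re} reached all $\alpha>\frac12$, and Deift and Killip \cite{DK} treated all $L^2$ potentials. The exponent $\frac12$ is optimal \cite{KU}. Simon \cite{Si2} conjectured that it is also the right exponent for $-\Delta+V$ in higher dimensions; see the surveys \cite{DeK,De3}. One may expect the same in a magnetic field, which makes the motion essentially one-dimensional. We show that this magnetic version of the conjecture is false, and that the critical exponent is $\frac23$.

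In the first part of the paper we prove stability for $\alpha>\frac23$. As in the work of Denisov \cite{De1} and Perelman \cite{Pe}, we estimate the outgoing amplitude of the resolvent at complex energies. The WKB phase is replaced by an operator-valued evolution, a device which appears in a different setting in \cite{De2}. In our case this evolution acts on the lowest Landau level, and it is bounded only very near the real axis. We therefore let the distance to the axis shrink as the wave moves out. The estimates close because no part of the wave travels faster than its component in the lowest level.

In the second part we construct a smooth potential, decaying at every rate $\alpha<\frac23$, for which there is no absolutely continuous spectrum. The idea is as follows. A one-dimensional potential of size $R^{-\alpha}$ on an interval of length $R$ can reflect a band of momenta of width about $R^{1-2\alpha}$. A potential of the same size also makes the particle drift across the field, through a distance of about $R^{1-\alpha}$ which depends on its momentum. In this way about $R^{1-\alpha}$ bands can be sent to separate mirrors, and together they have width $R^{2-3\alpha}$. Sparse sequences of barriers are a familiar source of singular spectrum \cite{Pea,SS}. The additional difficulty here is that a reflected particle does not retrace its path. We use opposite drifts on the two sides of the origin to close the path into a ring.

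We do not decide the borderline case $\alpha=\frac23$, and we do not determine the type of the singular spectrum in the example.

\section{Perturbations with decay exponent above $2/3$}

Write $x=(x_\perp,z)$, $x_\perp=(x_1,x_2)$ and $D_j=-i\partial/\partial x_j$. After a dilation the field has unit strength. Subtracting the ground state energy, we consider
\[
H=H_0+V,\qquad H_0=-\partial_z^2+L,\qquad L=(D_1-x_2)^2+D_2^2-1,
\]
where $V$ is real and bounded. The spectrum of $L$ in $L^2(\R^2)$ consists of the eigenvalues $2n$, $n\ge0$, each of infinite multiplicity. We denote the eigenprojections by $P_n$ and put $P=P_0$. If $V$ tends to zero at infinity, the essential spectrum of $H$ is $[0,\infty)$ \cite{AHS}.

We regard functions on $\R^3$ as functions of $z$ with values in $L^2(\R^2)$. The norms of $L^2(\R^2)$ and $L^2(\R^3)$ are written $\|\cdot\|$ and $\|\cdot\|_2$. Inner products are linear in the first argument. The result of this section needs decay in one direction only.

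\begin{theorem}\label{stable}
Let $V$ be bounded, and let $|V(x_\perp,z)|\le C_0z^{-\alpha}$ for $z\ge1$, where $\alpha>\frac23$. Then the absolutely continuous part of $H$ has infinite multiplicity at almost every positive energy. In particular, if $|V(x)|\le C_0(1+|x|)^{-\alpha}$, this part is unitarily equivalent to $H_0$.
\end{theorem}

We place a source far out on the $z$ axis and show that, on average over the energy, the wave which it emits reaches infinity.

We may assume that $\alpha<1$. Fix a compact interval $I\subset(0,\infty)$, and let $k=\xi+i\eta$ with $\xi\in I$ and $0<\eta\le1$. Let $a\ge2$ be so large that $2C_0a^{-\alpha}\le\xi^2$ on $I$. For $R>a$ put $V_R=V1_{\{z<R\}}$. For a unit vector $f\in\Ran P$ put
\[
\varphi=\beta(z-a)f,\quad \beta(z)=e^z1_{[-1,0]}(z),\qquad
u=(H_0+V_R-k^2)^{-1}\varphi .
\]
The function $\psi=e^{-ik(z-a)}u$ satisfies
\begin{equation}\label{env}
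\psi''+2ik\psi'=(L+V_R)\psi,\qquad z>a.
\end{equation}
In this section the constants $C$ depend only on $I$, $\alpha$, $C_0$ and $\|V\|_\infty$.

\begin{lemma}\label{energy}
If $b\ge a$ and $\eta\le b^{\alpha-1}$, then
\[
\int_I\int_a^{2b}\bigl(\|\psi'\|^2+\|(1-P)\psi\|^2\bigr)\,dz\,d\xi\le C\eta^{-1}.
\]
\end{lemma}

\begin{proof}
Consider
\[
F(z)=\|\psi\|^2+\Imm\bigl(k^{-1}\langle\psi',\psi\rangle\bigr)
=e^{2\eta(z-a)}\Imm\bigl(k^{-1}\langle u',u\rangle\bigr).
\]
For $z\ge a$ the equation for $u$ gives
\[
e^{-2\eta(z-a)}F(z)=\frac{\eta}{|k|^2}\int_z^\infty
\bigl(\|u'\|^2+\langle(L+V_R+|k|^2)u,u\rangle\bigr)\,dz'.
\]
Hence $F\ge0$. Since $\langle H_0u,u\rangle\le C(1+\|u\|_2^2)$, we also get $F(a)\le C\eta(1+\|u\|_2^2)$. If $\mu_R$ is the spectral measure of $\varphi$ for $H_0+V_R$, then
\begin{equation}\label{poisson}
\eta\|u\|_2^2=\int\frac{\eta\,d\mu_R(\lambda)}{(\lambda-\xi^2+\eta^2)^2+4\xi^2\eta^2}.
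\end{equation}
It follows that $\int_IF(a)\,d\xi\le C$.

By \eqref{env},
\[
F'=-\frac{\eta}{|k|^2}\bigl(\|\psi'\|^2+\langle(L+V_R)\psi,\psi\rangle\bigr).
\]
The definition of $F$ implies $\|\psi\|^2\le2F+|k|^{-2}\|\psi'\|^2$. Also $L\ge2(1-P)$ and $C_0z^{-\alpha}\le|k|^2/2$. Therefore
\[
F'+\frac{\eta}{2|k|^2}\bigl(\|\psi'\|^2+\|(1-P)\psi\|^2\bigr)
\le\frac{2C_0\eta}{|k|^2}\,z^{-\alpha}F.
\]
Our assumption gives $\eta\int_a^{2b}z^{-\alpha}dz\le C$. As $F(2b)\ge0$, Gronwall's inequality bounds the inner integral in the lemma by $CF(a)/\eta$.
\end{proof}

Next we remove the forward scattering within the lowest level. Define operators $U(z,k)$ on $\Ran P$ by
\[
2ik\,U'=PV(z)P\,U,\qquad U(a,k)=1 .
\]
Since $PVP$ is self-adjoint and $|\operatorname{Re}(2ik)^{-1}|\le C\eta$,
\begin{equation}\label{Ubound}
\|U(z,k)^{-1}\|\le\exp(C\eta z^{1-\alpha}).
\end{equation}
The amplitude
\[
y(z,k)=U(z,k)^{-1}P\Bigl(\psi+\frac{\psi'}{2ik}\Bigr)
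\]
is analytic in $k$ in the open first quadrant. By \eqref{env},
\begin{equation}\label{yprime}
y'=\frac1{2ik}\,U^{-1}PV\Bigl((1-P)\psi-\frac{P\psi'}{2ik}\Bigr),\qquad a<z<R.
\end{equation}

Fix $g\in C_0^\infty(I)$. For a function $h$ analytic in the quadrant put
\[
\ell_\eta(h)=\int h(\xi+i\eta)\bigl(g(\xi)+i\eta g'(\xi)\bigr)\,d\xi .
\]
The Cauchy--Riemann equations and an integration by parts give
\begin{equation}\label{shift}
\ell_\eta(h)=\ell_{\eta_0}(h)-\int_\eta^{\eta_0}\!\!\int t\,h(\xi+it)g''(\xi)\,d\xi\,dt,
\qquad 0<\eta\le\eta_0 .
\end{equation}

\begin{lemma}\label{transport}
If $\eta\le R^{\alpha-1}$, then
$\|\ell_\eta(y(R,\cdot))-\ell_\eta(y(a,\cdot))\|\le C_g\,a^{1-3\alpha/2}$.
\end{lemma}

\begin{proof}
Let $b=2^ja<R$ and $h=y(\min(2b,R),\cdot)-y(b,\cdot)$. By \eqref{Ubound}, \eqref{yprime}, the Schwarz inequality and Lemma~\ref{energy},
\[
\int_I\|h(\xi+it)\|\,d\xi\le Cb^{1/2-\alpha}t^{-1/2},\qquad 0<t\le b^{\alpha-1}.
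\]
Now \eqref{shift} with $\eta_0=b^{\alpha-1}$ gives
\[
\|\ell_\eta(h)\|\le C_g\,b^{1/2-\alpha}b^{(1-\alpha)/2}=C_g\,b^{1-3\alpha/2}.
\]
Since $\alpha>\frac23$, we can sum over $j\ge0$.
\end{proof}

When $V=0$, we have $y(a,k)=y_0(k)f$, where
\[
y_0(k)=\frac{i}{2k}\int\beta(z)e^{-ikz}dz=\frac{i(1-e^{ik-1})}{2k(1-ik)} .
\]
This function has no zeros on $I$.

\begin{lemma}\label{start}
For fixed $f$, the difference $\ell_\eta(y(a,\cdot))-\ell_\eta(y_0f)$ tends to zero as $a\to\infty$, uniformly in $R>a$ and $0<\eta\le1$.
\end{lemma}

\begin{proof}
Let $u_0=(H_0-k^2)^{-1}\varphi$. Then $u-u_0=-(H_0+V_R-k^2)^{-1}V_Ru_0$. The values at $z=a$ of a function and of its $z$-derivative are controlled by its graph norm for $H_0$. Hence
\[
\|y(a,k)-y_0(k)f\|\le C\eta^{-1}\min(1,\|Vu_0\|_2),
\]
where the first bound comes from estimating $u$ and $u_0$ separately. The function $u_0(x_\perp,z+a)$ does not depend on $a$, so $\|Vu_0\|_2\to0$ for each $k$. Apply \eqref{shift} with $\eta_0=1$ and dominated convergence.
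\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
For $z\ge R$ we have $Pu(z)=e^{ik(z-R)}Pu(R)$. Thus $P\psi'(R)=0$ and $\|Pu(R)\|^2\le2\eta\|u\|_2^2$. Take $\eta=1/R$. By \eqref{Ubound},
\begin{equation}\label{flux}
\|y(R,\xi+i/R)\|^2\le C\eta\|u\|_2^2 .
\end{equation}

Let $f_1,\dots,f_m$ be orthonormal in $\Ran P$, and let $y_j$ be the amplitude for $f=f_j$. By \eqref{flux} and \eqref{poisson}, the matrix functions
\[
\bigl(\langle y_j(R,\xi+i/R),f_i\rangle\bigr)_{i,j=1}^m
\]
are bounded in $L^2(I)$. Let $A_a(\xi)$ be a weak limit of them along a sequence $R\to\infty$. Then
\begin{equation}\label{HS}
\int_I\|A_a(\xi)\|_{HS}^2\,d\xi\le Cm,
\end{equation}
with $C$ independent of $a$ and $m$. Lemmas \ref{transport} and \ref{start} show that $\int gA_a\,d\xi$ tends to $\int gy_0\,d\xi$ times the identity matrix as $a\to\infty$. Since $g$ is arbitrary, $A_a\to y_0\cdot\mathrm{Id}$ weakly in $L^2(I)$.

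For $c\in\mathbb C^m$ let $\mu^c$ be the spectral measure of $\beta(z-a)\sum c_jf_j$ for $H$. It is the weak limit of the corresponding measures for $H_0+V_R$. Let $w\ge0$ be continuous and supported in the interior of $I$. The integral of the kernel in \eqref{poisson} against $w(\xi)\,d\xi$ converges to $\pi w(\sqrt\lambda)/(4\lambda)$ as $\eta\to0$, uniformly in $\lambda$; the limit is understood to be zero for $\lambda\le0$. By \eqref{flux} and the weak lower semicontinuity of the norm,
\[
\int w(\xi)|A_a(\xi)c|^2d\xi\le C\int_0^\infty w(\sqrt\lambda)\,d\mu^c(\lambda).
\]
Therefore $|A_a(\xi)c|^2\le C(\mu^c)'(\xi^2)$ almost everywhere. The density $(\mu^c)'(\lambda)$ is a quadratic form in $c$. Its rank is at most the multiplicity $\mathfrak n(\lambda)$ of the absolutely continuous part of $H$. Hence $\operatorname{rank}A_a(\xi)\le\mathfrak n(\xi^2)$ almost everywhere.

Fix an integer $n$ and let $S=\{\xi\in I:\mathfrak n(\xi^2)\le n\}$. On $S$ we have $|\operatorname{tr}A_a|^2\le n\|A_a\|_{HS}^2$. Letting $a\to\infty$ and using \eqref{HS}, we obtain
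\[
m^2\int_S|y_0|^2d\xi\le Cnm .
\]
As $m$ is arbitrary, $S$ has measure zero. This proves the first assertion. The second follows, because in that case the negative spectrum is discrete.
\end{proof}

\noindent{\it Remark.} We used only that $L\ge0$ and that $0$ is an isolated eigenvalue of $L$ of infinite multiplicity. So the first assertion also holds for a constant field of maximal rank in any odd dimension $d\ge3$.

\section{The case of slower decay}

If $V$ depends on $z$ alone, the variables separate and the critical exponent is $\frac12$. The following theorem shows that for general potentials the exponent $\frac23$ cannot be lowered, even under strong smoothness assumptions.

\begin{theorem}\label{example}
There is a real $V\in C^\infty(\R^3)$ such that
\[
|\partial^\nu V(x)|\le C_{\nu,\alpha}(1+|x|)^{-\alpha}
\]
for every multi-index $\nu$ and every $\alpha<\frac23$, and such that $H_0+V$ has no absolutely continuous spectrum.
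\end{theorem}

The potential will be a sum of barriers of the following kind.

\begin{proposition}\label{barrier}
Let $V_{\rm in}\in C_0^\infty$ be real and supported in $Q=\{|x_\perp|\le r,\ |z|\le r\}$. Let $N\ge0$, let $I\subset(2N,2N+2)$ be a compact interval, and let $\frac12<\alpha<\frac23$ and $\delta>0$. For every sufficiently large $R$ there are a real $W\in C_0^\infty$ and a set $\mathcal E\subset I$, with $|I\setminus\mathcal E|\le\delta$, which have the following properties.
\begin{enumerate}
\item[(a)] $W$ is supported in $\{R\le|z|\le4R,\ |x_\perp|\le3R\}$, and $|\partial^\nu W|\le C_\nu R^{-\alpha}$ with $C_\nu$ independent of $R$.
\item[(b)] Suppose that $|V|\le1$ and that $V=V_{\rm in}+W$ for $|z|\le5R$. Then the spectral measure $\mu$ of any unit vector $\varphi\in L^2(Q)$ for $H_0+V$ satisfies $\mu_{ac}(\mathcal E)\le\delta$.
\end{enumerate}
\end{proposition}

To prove (b) we solve $(H-E)u=\varphi$ approximately, with $u$ supported in $|z|\le5R$, and pair the result with a generalized eigenfunction. We need four lemmas. Throughout, $\jx=(1+|x|^2)^{1/2}$, and $\vartheta\in C_0^\infty(0,1)$ is a fixed function with $0\le\vartheta\le2$ and $\int\vartheta=1$.

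We first recall the eigenfunction expansion; see \cite[Section C.5]{Si1}. Let $V$, $\varphi$ and $\mu$ be as in (b), and let $\mu_{e,\varphi}$ denote the mixed spectral measures. Put $\hat e(E)=\mu'(E)^{-1/2}\mu_{e,\varphi}'(E)$ where $\mu'(E)>0$, and $\hat e(E)=0$ elsewhere. Then $\int|\hat e|^2dE\le\|e\|_2^2$. By the diamagnetic inequality \cite{AHS}, the operator $\jx^{-2}(H_0+2)^{-1}$ is Hilbert--Schmidt. Hence so is $\jx^{-2}1_I(H)$, with a bound independent of $V$. Consequently, for almost every $E\in I$ there is a distributional solution $\Psi_E$ of $H\Psi_E=E\Psi_E$ such that $\hat e(E)=\langle e,\Psi_E\rangle$ almost everywhere for each $e\in\jx^{-2}L^2$. Moreover,
\begin{equation}\label{gef}
|\langle\varphi,\Psi_E\rangle|^2=\mu'(E),\qquad
\int_I\|\jx^{-2}\Psi_E\|_2^2\,dE\le C_I .
\end{equation}
The first lemma averages over the energy when the test function itself depends on the energy. It plays the part of the Fourier estimates in \cite{Ki}.

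\begin{lemma}\label{diag}
Let $K(E)$, $E\in I$, be operators from a separable Hilbert space into $L^2(\R^3)$, such that $\jx^2K(E)$ is $C^1$ in the Hilbert--Schmidt norm. Suppose that $\|K\|_{HS}\le A$ and $\|\partial_EK\|_{HS}\le RA$, where $R\ge1$. Then
\[
\int_I\|K(E)^*\Psi_E\|^2dE\le C_IRA^2 .
\]
\end{lemma}

\begin{proof}
Put $F(E,E')=K(E')^*\Psi_E$. For fixed $E'$, sum the inequality $\int|\hat e|^2\le\|e\|_2^2$ over an orthonormal basis. This gives $\int\|F\|^2dE\le A^2$ and $\int\|\partial_{E'}F\|^2dE\le R^2A^2$. It remains to integrate over $E$ the elementary bound
\[
\|F(E,E)\|^2\le\int_I\bigl(|I|^{-1}\|F\|^2+2\|F\|\,\|\partial_{E'}F\|\bigr)\,dE'. \qedhere
\]
\end{proof}

The second lemma provides the mirrors. For real $q\in C_0^\infty(\R)$, let $\psi_+$ be the solution of $-\psi''+q\psi=k^2\psi$ which equals $e^{ikz}+\mathsf re^{-ikz}$ to the left of the support and $te^{ikz}$ to the right. The averaging over phases in the proof goes back to \cite{ATAF}.

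\begin{lemma}\label{mirror}
Let $\mathcal K\subset(0,\infty)$ be a compact interval and let $\tau>0$. For all small $\epsilon>0$ and every interval $J\subset\mathcal K$ there is a real $q$, supported in $(0,C(|J|\epsilon^{-2}+\epsilon^{-1}))$, such that
\[
|q|\le2\epsilon,\qquad |q^{(m)}|\le C_m\epsilon,\qquad\int_J|t(k)|^2dk\le\tau|J| .
\]
The constants do not depend on $\epsilon$ or $J$.
\end{lemma}

\begin{proof}
Consider first a single grating $q=\epsilon\vartheta(\epsilon z/b)\cos2\kappa z$ with $\kappa\in\mathcal K$. Write $\psi=p_+e^{ikz}+p_-e^{-ikz}$ and $\psi'=ik(p_+e^{ikz}-p_-e^{-ikz})$. Then
\[
p_\pm'=\pm\frac{q}{2ik}\bigl(p_\pm+e^{\mp2ikz}p_\mp\bigr).
\]
Let $k=\kappa+\epsilon\lambda$ and $s=\epsilon z$. As $\epsilon\to0$, the rapidly oscillating terms average out. The fundamental matrix on $0\le s\le b$ converges, uniformly for $\kappa\in\mathcal K$ and $|\lambda|\le1$, to that of
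\[
\frac{dp_\pm}{ds}=\pm\frac{\vartheta(s/b)}{4i\kappa}\,e^{\mp2i\lambda s}p_\mp .
\]
For $\lambda=0$ this system has $|t|^{-1}=\cosh(b/4\kappa)$. Hence we can fix $b$ and $c>0$ so that $|t(k)|^2\le\tau/4$ whenever $|k-\kappa|\le c\epsilon$ and $\epsilon$ is small.

Choose a $c\epsilon$-net in $J$ with at most $1+|J|/(c\epsilon)$ points. Place the corresponding gratings in a row, separated by independent random gaps which are uniformly distributed in $[0,\pi/\min\mathcal K]$. For two scatterers separated by a gap $d$,
\[
|t|^2=\frac{|t_1|^2|t_2|^2}{\bigl|1-|\mathsf r_1\mathsf r_2|e^{i(2kd+\phi)}\bigr|^2},
\]
where $\phi$ does not depend on $d$. The mean over a uniformly distributed phase is
\[
\frac{|t_1|^2|t_2|^2}{1-|\mathsf r_1\mathsf r_2|^2}\le\min(|t_1|^2,|t_2|^2).
\]
The law of $2kd$ modulo $2\pi$ is at most twice the uniform law. Given $k\in J$, choose a grating with $|k-\kappa|\le c\epsilon$, and average successively over the two gaps next to it. For the whole row we obtain $\mathbb E|t(k)|^2\le\tau$. Integrating over $J$, we see that some choice of the gaps works.
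\end{proof}

Write $\mathsf r=|\mathsf r|\rho$ with $|\rho|=1$. We shall use the solution
\begin{equation}\label{standing}
\psi=\frac{\psi_++\rho\overline{\psi_+}}{1+|\mathsf r|}.
\end{equation}
To the left of the mirror it equals $e^{ikz}+\rho e^{-ikz}$. To the right it is a combination of $e^{\pm ikz}$ with coefficients bounded by $|t|$. Moving the mirror a distance $\ell$ to the right multiplies $\rho$ by $e^{2ik\ell}$. If $|q|\le1$, then
\begin{equation}\label{dos}
\int_{\mathcal K}|\psi(z,k)|^2dk\le C_{\mathcal K}\quad\text{for all }z.
\end{equation}
Indeed, $\frac1{2\pi}\int_{\mathcal K}|\psi_+|^2dk$ is bounded by the diagonal of the kernel of a spectral projection, and hence by a multiple of the diagonal of the kernel of $(-\partial_z^2+q+2)^{-1}$.

The third lemma describes the drift. Put
\[
w=R^{(2-3\alpha)/4},\qquad
g(z)=\operatorname{sgn}(z)\,\frac{R^{-\alpha}}{w}\,\vartheta\Bigl(\frac{|z|}R-1\Bigr),\qquad
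\gamma(z)=\int_0^zg .
\]
The function $\gamma$ is even. It vanishes for $|z|\le R$ and equals $\Gamma=R^{1-\alpha}/w$ for $|z|\ge2R$. Let $T_s=e^{-isD_1}$ be the translation by $s$ in $x_1$, and let $X=x_2-D_1$. Then $T_s$ commutes with $L$ and with $X$. Since $L=X^2+D_2^2-1$ is a harmonic oscillator, $X$ maps $\Ran P_n$ into $\Ran P_{n-1}\oplus\Ran P_{n+1}$, where $P_{-1}=0$. For $f\in\Ran P_n$ put $f^\flat=\frac12(P_{n-1}-P_{n+1})Xf$, so that $(L-2n)f^\flat=-Xf$. For $\sigma=\pm1$ and $s_0\in\R$ define the beam
\[
B_{\sigma,s_0}f=e^{i\sigma kz}\,T_{s_0+\sigma\gamma(z)/2k}\bigl(f+g(z)f^\flat\bigr).
\]

\begin{lemma}\label{drift}
Let $E=k^2+2n$, with $k$ in a compact subset of $(0,\infty)$. Then
\[
(H_0+g(z)x_2-E)B_{\sigma,s_0}f=e^{i\sigma kz}\,T_{s_0+\sigma\gamma(z)/2k}\sum_ic_i(z,k)M_if .
\]
The sum is finite, and the $M_i$ are fixed continuous operators on the Schwartz space. The coefficients vanish outside $R\le|z|\le2R$, and $|c_i|+|\partial_kc_i|\le CR^{-2\alpha}$.
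\end{lemma}

\begin{proof}
Write the beam as $e^{i\sigma kz}v$. We have to compute
\[
-v''-2i\sigma kv'+(L-2n+gx_2)v .
\]
Differentiating the translation in the second term produces $-gD_1v$, which turns $gx_2$ into $gX$. Now
\[
(L-2n+gX)(f+gf^\flat)=g^2Xf^\flat .
\]
Each remaining term contains one of the factors $g^2$, $g'$, $g''$, and these are $O(R^{-2\alpha})$.
\end{proof}

The kernel of $P_n$ is a polynomial times a Gaussian in $x_\perp-x_\perp'$, multiplied by $e^{i(x_1-x_1')(x_2+x_2')/2}$. Let $\mathcal G=L^2(\{|x_\perp|\le r\})$. It follows that $P_n$ maps $\mathcal G$ continuously into the Schwartz space. It also follows that $MP_n$ is Hilbert--Schmidt on $\mathcal G$ for every continuous operator $M$ on that space.

The last lemma concerns the region inside the barrier. For $E\in I$ put $k_n=\sqrt{E-2n}$, $0\le n\le N$, and $\mathbf P=\sum_{n\le N}P_n$. Let $\omega=(\omega_0,\dots,\omega_N)\in\mathbb T^{N+1}$ with all $\omega_n\ne1$, and put $\mathsf c_n=\omega_n/(1-\omega_n)$. For $h\in L^2(Q)$ define
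\[
G(E,\omega)h=u^{\rm cl}+\sum_{n\le N}\sum_{\sigma=\pm1}u_{n,\sigma},
\]
where
\begin{align*}
u^{\rm cl}&=\bigl(H_0+(2N+2)\mathbf P-E\bigr)^{-1}(1-\mathbf P)h,\\
u_{n,\sigma}(z)&=\frac i{2k_n}\int e^{i\sigma k_n(z-z')}
\bigl(1_{\{\sigma(z-z')>0\}}+\mathsf c_n\bigr)P_nh(z')\,dz'.
\end{align*}
Then $(H_0-E)G(E,\omega)h=h$, and
\begin{equation}\label{far}
u_{n,\sigma}=e^{i\sigma k_nz}f_{n,\sigma}\ \ (\sigma z\ge r),\qquad
u_{n,\sigma}=\omega_ne^{i\sigma k_nz}f_{n,\sigma}\ \ (\sigma z\le-r).
\end{equation}
Here $f_{n,\sigma}=P_nh_{n,\sigma}$, with $h_{n,\sigma}\in\mathcal G$ and $\|h_{n,\sigma}\|\le C|1+\mathsf c_n|\,\|h\|_2$. Thus a wave leaving on one side comes back from the other with the factor $\omega_n$.

The operator $H_0+(2N+2)\mathbf P-E$ is strictly positive, and $\mathbf P$ has a Gaussian kernel. The Combes--Thomas argument \cite{CT} therefore shows that $u^{\rm cl}$ and its gradient decay exponentially in the $L^2$ sense, uniformly for $E\in I$ and $\|h\|_2\le1$.

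\begin{lemma}\label{inner}
There is $\Lambda$ with the following property. For all large $R$ and every measurable $\omega^0:I\to\mathbb T^{N+1}$ there is $\ell\in[0,R]$ such that the phases $\omega_n=\omega_n^0(E)e^{4ik_n\ell}$ satisfy
\begin{equation}\label{inv}
\max_n|\mathsf c_n|<\Lambda,\qquad
\bigl\|(1+V_{\rm in}G(E,\omega))^{-1}\bigr\|_{L^2(Q)\to L^2(Q)}<\Lambda
\end{equation}
for all $E\in I$ outside a set of measure $\delta/2$.
\end{lemma}

\begin{proof}
The operator $V_{\rm in}G$ on $L^2(Q)$ is Hilbert--Schmidt. It is analytic in $E$ in a complex neighborhood of $I$, and affine in $\mathsf c\in\mathbb C^{N+1}$. For $\mathsf c=0$ and $\Imm E>0$, the operator $G$ is the resolvent of $H_0$, so $1+V_{\rm in}G$ is invertible. Hence, for all but finitely many $E\in I$, the regularized determinant $\det_2(1+V_{\rm in}G)$ is a nonzero entire function of $\mathsf c$. As $\omega_n$ runs over the circle, $\mathsf c_n$ runs over the line $\operatorname{Re}\mathsf c_n=-\frac12$. So the determinant is nonzero for almost every $\omega$.

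The subsets of $I\times\mathbb T^{N+1}$ defined by \eqref{inv} are therefore open, and they increase to a set of full measure as $\Lambda\to\infty$. For large $\Lambda$ there is a continuous $\Phi$, with $0\le\Phi\le1$, which equals $1$ wherever \eqref{inv} fails and has $\iint\Phi\,dE\,d\omega<\delta/4$. Here $d\omega$ is the normalized Haar measure.

The analytic functions $k_n(E)$ are linearly independent, so their values are rationally independent for almost every $E$. For such $E$, Weyl's theorem gives
\[
\frac1R\int_0^R\Phi\bigl(E,(\omega_n^0e^{4ik_n\ell})_n\bigr)\,d\ell\longrightarrow\int\Phi(E,\omega)\,d\omega
\]
uniformly in $\omega^0$. Integrate over $E$ and choose $\ell$ by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
Fix $\Lambda$ from Lemma \ref{inner}. Let $\mathcal K\subset(0,\infty)$ be a compact interval containing all $k_n(E)$, $E\in I$. A small $\tau>0$ will be chosen at the end. The constants $C$ below do not depend on $\tau$, $R$, $V$ or $\varphi$.

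\smallskip
{\it The barrier.} Put $s(k)=\Gamma/2k$ and
\[
J_j=\{k\in\mathcal K:\ jw^2\le s(k)<(j+1)w^2\}.
\]
Then $|J_j|\le Cw^2/\Gamma$. Note that $w^2\ll\Gamma\ll R$, because $\alpha>\frac12$. For each nonempty $J_j$ let $q_j$ be given by Lemma \ref{mirror} with $\epsilon=R^{-\alpha}$. Its length is at most a $\tau$-dependent multiple of
\[
w^3R^{3\alpha-1}+R^\alpha=R/w+R^\alpha .
\]
This is less than $R$ when $R$ is large. It is here that we need $\alpha<\frac23$.

Let $\theta\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. Let $\theta_j$ be supported in $(jw^2,(j+1)w^2)$ and equal to $1$ at distance at least $1$ from the ends of this interval. We take these functions with values in $[0,1]$ and with uniformly bounded derivatives. For $\ell\in[0,R]$ put
\[
W=\theta\Bigl(\frac{x_2}w\Bigr)\Bigl[g(z)\,x_2\,\theta\Bigl(\frac{x_1}R\Bigr)
+\sum_j\theta_j(|x_1|)\,q_j(|z|-2R-\ell)\Bigr].
\]
This function satisfies (a).

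For $k\in J_j$ let $\psi$, $\rho$ and $t$ be the quantities in \eqref{standing} for the mirror $q_j(z-2R-\ell)$. The phases $\omega_n=\rho(k_n)^2$ have the form $\omega_n^0(E)e^{4ik_n\ell}$. We choose $\ell$ by Lemma \ref{inner}. Let $\mathcal E$ be the set of $E\in I$ for which \eqref{inv} holds and each $k=k_n$ satisfies
\begin{equation}\label{good}
\operatorname{dist}(s(k),w^2\mathbb Z)\ge w,\qquad
|t(k)|\le\tau^{1/4},\qquad
\int_{-5R}^{5R}|\psi|^2dz\le R^3 .
\end{equation}
The first condition fails on a set of measure at most $C/w$. By Lemma \ref{mirror}, the second fails on a set of measure at most $C\tau^{1/2}$. There are fewer than $R$ mirrors, so by \eqref{dos} the third fails on a set of measure at most $C/R$. Thus $|I\setminus\mathcal E|\le\delta$ if $\tau$ is small and $R$ is large.

\smallskip
{\it The approximate solution.} Let $V$ and $\varphi$ be as in (b), and let $E\in\mathcal E$. Put $h=(1+V_{\rm in}G)^{-1}\varphi$. Then
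\[
(H_0+V_{\rm in}-E)Gh=\varphi,\qquad \|h_{n,\sigma}\|\le C .
\]
We continue each $u_{n,\sigma}$ around the ring. Writing $k=k_n$, $s=s(k)$ and $f=f_{n,\sigma}$, set
\[
v_{n,\sigma}=
\begin{cases}
\psi(\sigma z)\,T_{\sigma s}f, & \sigma z\ge2R,\\
B_{\sigma,0}f+\rho B_{-\sigma,2\sigma s}f, & r\le\sigma z\le2R,\\
u_{n,\sigma}+\rho B_{-\sigma,2\sigma s}f, & |z|\le r,\\
\rho^2B_{\sigma,0}f+\rho B_{-\sigma,2\sigma s}f, & -2R\le\sigma z\le-r,\\
\rho\,\psi(-\sigma z)\,T_{\sigma s}f, & \sigma z\le-2R .
\end{cases}
\]
The pieces match at $|z|=r$ by \eqref{far}, since $\omega_n=\rho^2$. Near $|z|=2R$ both beams are translated by $\sigma s$, so the pieces match there too. Let $\zeta\in C_0^\infty(-5,5)$ equal $1$ on $[-4,4]$, and put
\[
u=\zeta(z/R)\Bigl(u^{\rm cl}+\sum_{n,\sigma}v_{n,\sigma}\Bigr).
\]
Then $(H-E)u=\varphi+e_1+e_2+e_3$, where the errors are as follows.

The term $e_1$ collects the residuals from Lemma \ref{drift}. It is a sum of boundedly many terms $c(E)K(E)h_{n,\sigma}$, with $|c|=1$. Each $K(E):\mathcal G\to L^2(\R^3)$ is smooth in $E$ and satisfies $\|K\|_{HS}\le CR^{1/2-2\alpha}$. Differentiation in $E$ costs at most a factor $CR$, since $|z|\le2R$ and the translations have derivatives $O(\Gamma)$. The scalars $c(E)$ and the vectors $h_{n,\sigma}$ need not be regular in $E$. By Lemma \ref{diag},
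\[
\int_{\mathcal E}|\langle e_1,\Psi_E\rangle|^2dE\le CR^{2-4\alpha}.
\]

The term $e_2$ comes from applying $[-\partial_z^2,\zeta(z/R)]$ to the $v_{n,\sigma}$, behind the mirrors. It is a sum of boundedly many terms $c(E)K(E)h_{n,\sigma}$, where now $|c|\le\tau^{1/4}$ and
\[
K(E)=[-\partial_z^2,\zeta(z/R)]\,1_{\{\pm z>0\}}\,e^{i\sigma'k_nz}\,T_{\sigma s}P_n,\qquad\sigma'=\pm1 .
\]
Here $\|K\|_{HS}\le CR^{-1/2}$ and $\|\partial_EK\|_{HS}\le CR^{1/2}$. By Lemma \ref{diag},
\[
\int_{\mathcal E}|\langle e_2,\Psi_E\rangle|^2dE\le C\tau^{1/2}.
\]

The term $e_3$ contains the remaining errors, which are of three kinds.
\begin{itemize}
\item $W$ differs from $g(z)x_2$ in the drift regions, and from the relevant $q_j$ in the mirror regions. By the first condition in \eqref{good}, this happens only at distance at least $w-1$ from the center of the beam.
\item $V_{\rm in}$ acts on the returning beams $B_{-\sigma,2\sigma s}f$. Their centers are at distance $2s\ge\Gamma/C$ from the axis.
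\item $W$ and the cutoff act on $u^{\rm cl}$. This happens only for $|z|\ge R$.
\end{itemize}
The functions $f$ and $f^\flat$ lie in a bounded subset of the Schwartz space, and $w$ and $\Gamma$ are positive powers of $R$. Using also the last condition in \eqref{good} and the decay of $u^{\rm cl}$, we find that $\|\jx^2e_3\|_2=O(R^{-m})$ for every $m$, uniformly on $\mathcal E$. By \eqref{gef},
\[
\int_{\mathcal E}|\langle e_3,\Psi_E\rangle|^2dE\le CR^{-1}.
\]

\smallskip
{\it Conclusion.} The function $u$ is locally in $H^2$, and $u$, $\nabla u$ and $(H-E)u$ decay rapidly in the $L^2$ sense. Hence $\langle(H-E)u,\Psi_E\rangle=0$. By \eqref{gef},
\[
\mu_{ac}(\mathcal E)=\int_{\mathcal E}|\langle e_1+e_2+e_3,\Psi_E\rangle|^2dE
\le C\bigl(R^{2-4\alpha}+\tau^{1/2}+R^{-1}\bigr).
\]
Since $\alpha>\frac12$, this is at most $\delta$ if we first take $\tau$ small and then $R$ large.
\end{proof}

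\begin{proof}[Proof of Theorem \ref{example}]
Let $\alpha_p\in(\frac12,\frac23)$ increase strictly to $\frac23$. Let $I_p$ be a sequence in which every compact subinterval of $(0,\infty)\setminus2\mathbb Z$ with rational endpoints occurs infinitely often.

Suppose that $W_1,\dots,W_{p-1}$ have been chosen. Apply Proposition \ref{barrier} with
\[
V_{\rm in}=W_1+\dots+W_{p-1},\quad I=I_p,\quad\alpha=\alpha_{p+1},\quad\delta=2^{-p},
\]
and with some $r\ge p$ such that $Q$ contains the support of $V_{\rm in}$. We obtain $W_p$ and $\mathcal E_p$. Take the radius $R_p>5R_{p-1}$ so large that
\[
|\partial^\nu W_p(x)|\le(1+|x|)^{-\alpha_p}\quad\text{for }|\nu|\le p .
\]
The supports of the $W_p$ are disjoint. So $V=\sum W_p$ is smooth, satisfies $|V|\le1$, and has the required decay.

Let $\varphi$ be a compactly supported unit vector, with spectral measure $\mu$ for $H_0+V$. Let $I$ be one of our intervals. For all large $p$ with $I_p=I$,
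\[
\mu_{ac}(I)\le2^{-p}+\mu_{ac}(I\setminus\mathcal E_p),\qquad|I\setminus\mathcal E_p|\le2^{-p}.
\]
Hence $\mu_{ac}(I)=0$. The intervals cover $(0,\infty)$ up to a countable set, and the negative spectrum is discrete. Thus $\mu_{ac}=0$. Since compactly supported vectors are dense, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATAF} P.~W. Anderson, D.~J. Thouless, E. Abrahams and D.~S. Fisher, New method for a scaling theory of localization, Phys. Rev. B 22 (1980), 3519--3526.

\bibitem{AHS} J. Avron, I. Herbst and B. Simon, Schr\"odinger operators with magnetic fields. I. General interactions, Duke Math. J. 45 (1978), 847--883.

\bibitem{CK} M. Christ and A. Kiselev, Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results, J. Amer. Math. Soc. 11 (1998), 771--797.

\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.

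\bibitem{DK} P. Deift and R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{De1} S. Denisov, Absolutely continuous spectrum of multidimensional Schr\"odinger operator, Int. Math. Res. Not. 2004, no.~74, 3963--3982.

\bibitem{De2} S. Denisov, An evolution equation as the WKB correction in long-time asymptotics of Schr\"odinger dynamics, Comm. Partial Differential Equations 33 (2008), 307--319.

\bibitem{De3} S. Denisov, Multidimensional $L^2$ conjecture: a survey, arXiv:1203.4255.

\bibitem{DeK} S. Denisov and A. Kiselev, Spectral properties of Schr\"odinger operators with decaying potentials, arXiv:math/0509668.

\bibitem{GL} C. G\'erard and I. \L aba, {\it Multiparticle Quantum Scattering in Constant Magnetic Fields}, Amer. Math. Soc., 2002.

\bibitem{Ki} A. Kiselev, Absolutely continuous spectrum of one-dimensional Schr\"odinger operators and Jacobi matrices with slowly decreasing potentials, Comm. Math. Phys. 179 (1996), 377--400.

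\bibitem{KU} S. Kotani and N. Ushiroya, One-dimensional Schr\"odinger operators with random decaying potentials, Comm. Math. Phys. 115 (1988), 247--266.

\bibitem{La} I. \L aba, Long-range one-particle scattering in a homogeneous magnetic field, Duke Math. J. 70 (1993), 283--303.

\bibitem{Pea} D. Pearson, Singular continuous measures in scattering theory, Comm. Math. Phys. 60 (1978), 13--36.

\bibitem{Pe} G. Perelman, Stability of the absolutely continuous spectrum for multidimensional Schr\"odinger operators, Int. Math. Res. Not. 2005, no.~37, 2289--2313.

\bibitem{Re} C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials, Comm. Math. Phys. 193 (1998), 151--170.

\bibitem{Si1} B. Simon, Schr\"odinger semigroups, Bull. Amer. Math. Soc. 7 (1982), 447--526.

\bibitem{Si2} B. Simon, Schr\"odinger operators in the twenty-first century, in {\it Mathematical Physics 2000}, Imperial College Press, 2000, 283--288.

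\bibitem{SS} B. Simon and T. Spencer, Trace class perturbations and the absence of absolutely continuous spectra, Comm. Math. Phys. 125 (1989), 113--125.

\end{thebibliography}

\end{document}
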